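\documentclass[11pt,letterpaper]{amsart}

\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Gr}{\mathrm{Gr}}

\numberwithin{equation}{section}

\title[Rational points on Fano varieties]
{Rational points on Fano varieties over global function fields}
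\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global field of characteristic $p>0$. We show that every projective $K$-scheme $V$ embeds in a smooth Fano variety $X$ with $X(K)=V(K)$, and that $X$ can be computed from $V$.

As applications, we prove that a smooth Fano variety over $K$ can have exactly one rational point, that the Brauer--Manin obstruction does not explain all failures of the Hasse principle on smooth Fano varieties, and that no algorithm decides whether a smooth Fano variety over $K$ has a rational point.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a global field and let $X/K$ be a Fano variety, by which we always mean a \emph{smooth}, projective, geometrically integral variety with ample anticanonical class. When $K$ is a number field, $X$ is rationally connected, and a conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that $X(K)$ is dense in the Brauer--Manin set $X(\A_K)^{\Br(X)}$. This would imply that $X(K)$ is either empty or Zariski dense, and that an algorithm can tell the two cases apart.

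Over global function fields, the conjecture is usually stated for separably rationally connected varieties; see \cite{Tian}. It was long unknown whether this class contains all Fano varieties. Waldron and Witaszek \cite{WW} recently showed that it does not, by constructing a Fano fourfold in characteristic two without free rational curves. This leaves open whether the arithmetic prediction holds for Fano varieties nonetheless.

\begin{question*}
Let $X$ be a Fano variety over a global function field $K$. Is $X(K)$ dense in $X(\A_K)^{\Br(X)}$? Is it at least nonempty when $X(\A_K)^{\Br(X)}$ is nonempty, and Zariski dense when it is nonempty?
\end{question*}

We answer all three questions negatively, over every global function field. In fact, being Fano puts no restriction on the set of rational points.

\begin{thm}\label{thm main}
Let $K$ be a global field of characteristic $p>0$ and let $V$ be a projective $K$-scheme. There is a Fano variety $X/K$ and a closed immersion $V\hookrightarrow X$ such that
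\[
X(K)=V(K).
\]
Moreover, equations for $X$ can be computed from equations for $V$.
\end{thm}

The proof is in two steps. Recall that a $\mu_p$-torsor over a $K$-variety $S$ gives an evaluation map $S(K)\to K^\times/K^{\times p}$. In Section~\ref{sec base} we use logarithmic differential forms to single out one rational point of a Fano variety.

\begin{thm}\label{thm base}
Let $K$ be a global field of characteristic $p>0$ and let $a\in K^\times\setminus K^{\times p}$. There are a Fano variety $S/K$, a point $s_0\in S(K)$ and a $\mu_p$-torsor over $S$ whose evaluation map sends $s_0$ to the class of $a$ and every other rational point to $1$.
\end{thm}

In Section~\ref{sec points} we turn this torsor into a Severi--Brauer scheme $P\to S$ whose rational points all lie over $s_0$. The variety $X$ is a smooth divisor in $P$ which meets the fibre over $s_0$ in a prescribed singular hypersurface. Most of the work consists in keeping the anticanonical class ample along the way.

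\subsection{Applications}
From now on, $K$ is a global field of characteristic $p>0$. Taking for $V$ a finite set of rational points, we obtain:

\begin{cor}\label{cor finite}
For every $r\geq 0$ there is a Fano variety over $K$ with exactly $r$ rational points. In particular, a Fano variety with a rational point need not be unirational over $K$.
\end{cor}

Cohomological obstructions are functorial, so their known limitations pass from $V$ to $X$.

\begin{cor}\label{cor BM}
There is a Fano variety $X/K$ such that
\[
X(K)=\emptyset\qquad\text{and}\qquad X(\A_K)^{\Br(X)}\neq\emptyset.
\]
One can even arrange that the \'etale Brauer--Manin set of $X$ is nonempty.
\end{cor}

Finally, no effectively testable refinement of these obstructions can suffice.

\begin{cor}\label{cor H10}
There is no algorithm which takes as input a Fano variety $X/K$ and decides whether $X(K)$ is empty.
\end{cor}

Our varieties carry nonzero global $1$-forms, so they are not separably rationally connected; see Remark~\ref{rmk SRC}. The conjecture for separably rationally connected varieties is therefore not affected.

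\subsection{Literature on rational points in characteristic \texorpdfstring{$p>0$}{p > 0}}
On the positive side, Tian \cite{Tian} proved the Hasse principle over global function fields for several classes of Fano complete intersections of low degree. For Manin's conjecture in this setting, see \cite{LT}.

The insufficiency of the \'etale Brauer--Manin obstruction was established by Poonen \cite{Poo10} in characteristic different from two, and by Viray \cite{Viray} in characteristic two. Their examples are fibred over curves with finitely many rational points. The idea of prescribing the fibres over finitely many points, which we use in Section~\ref{sec points}, comes from \cite{Poo10}. A Fano variety cannot dominate a curve of positive genus, and Theorem~\ref{thm base} provides the substitute for such a base. A simply connected fourfold on which the Brauer--Manin obstruction is insufficient was constructed in \cite{KPS}, and the insufficiency for weak approximation on a K3 surface was proved in \cite{Val26}. To our knowledge, none of the three corollaries above was known for Fano varieties over any global field.

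The use of differential forms on inseparable covers to constrain the rational curves on singular Fano varieties goes back to Koll\'ar \cite{Kol95}. The cover that we use is a quotient of an open subset of projective space by Hirokado's vector field \cite{Hir}, studied further in \cite{Eke,Langer}; we follow Ekedahl's description of it in terms of lines. In Proposition~\ref{prop finite} we recover a point from the values of the forms belonging to an invertible subsheaf of the absolute differentials. This technique is taken from the proof of \cite[Theorem~1.3]{Val}; see \cite{BV} for an application of it to Raynaud surfaces.

\section{Fano varieties with logarithmic forms}\label{sec base}
In this section we prove Theorem~\ref{thm base}. We construct a smooth quasi-projective variety $W$ of any large dimension $N$. Its anticanonical class grows linearly with $N$, while it has smooth \emph{projective} hypersurface sections of degree independent of $N$.

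\subsection{Preliminaries}
For a scheme $Y$ of characteristic $p$ we write $\Omega^1_Y=\Omega^1_{Y/\Ff_p}$. Let $C$ be the smooth projective curve with function field $K$. The space $\Omega^1_K$ is one-dimensional over $K$. For $u\in K^\times$, the form $\dlog(u)=du/u$ has at most simple poles on $C$, and it vanishes if and only if $u\in K^{\times p}$. We denote numerical equivalence by $\equiv$.

A property holds for a \emph{general} element of a finite-dimensional $K$-vector space if it holds on a nonempty Zariski open subset. Such elements exist because $K$ is infinite. We need the following form of Bertini's theorem; compare \cite{KA}.

\begin{lemma}\label{lemma Bertini}
Let $M$ be a smooth quasi-projective $K$-scheme of pure dimension $m$, let $Z\subset M$ be closed, and let $\Lambda$ be a finite-dimensional space of sections of a line bundle $\mathcal L$. For $x\in M(\bar K)$, let $r(x)$ be the rank of
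\[
\Lambda\otimes_K\bar K\longrightarrow \mathcal L\otimes\Oo_{M_{\bar K},x}/\mathfrak m_x^2.
\]
Assume that $r(x)=m+1$ for $x\notin Z$ and that $r(x)>\dim Z$ for $x\in Z$. Then the zero scheme of a general element of $\Lambda$ is a smooth divisor.
\end{lemma}
\begin{proof}
Consider the pairs $(x,f)$ such that $f$ maps to zero. Those with $x\notin Z$ form a set of dimension at most $m+\dim\Lambda-(m+1)$. Those with $x\in Z$ form a set of dimension at most $\dim Z+\dim\Lambda-(\dim Z+1)$. Neither set dominates $\Lambda$.
\end{proof}

\subsection{An inseparable cover}
Fix $N\geq 4$. In this subsection and the next we work over $\Ff_p$. Put
\[
U\coloneqq\Pp^N\setminus\Pp^N(\Ff_p),\qquad
q_{ij}\coloneqq y_iy_j^p-y_i^py_j=y_i\prod_{\lambda\in\Ff_p}(y_j-\lambda y_i),
\]
where $y_0,\ldots,y_N$ are homogeneous coordinates. The affine open sets $U_{ij}=\{q_{ij}\neq0\}$, for $i\neq j$, cover $U$. Let $\Gr$ be the Grassmannian of lines in $\Pp^N$, and let $F$ denote the Frobenius morphism, which raises coordinates to the $p$-th power.

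\begin{defi}
Let $W\subset U\times\Gr$ be the closed subscheme of pairs $(y,\ell)$ such that $y\in\ell$ and $y\in F(\ell)$. We denote the first projection by $\pi\colon W\to U$, and we put $W_{ij}=\pi^{-1}(U_{ij})$. We write $H$ for the class of $\Oo_W(1)=\pi^*\Oo(1)$, and also for its pullback to any scheme over $W$.
\end{defi}

Let us write down equations for $W_{ij}$. Take a point $(y,\ell)$ with values in a ring $R$, and normalise $y_i=1$. View $\ell$ as a direct summand of $R^{N+1}$ of rank two. Then $\ell=Ry\oplus\ell'$, where $\ell'$ is the kernel of the $i$-th coordinate. The condition $y\in F(\ell)$ means that $(y_k^p-y_k)_k\in F(\ell')$. As $y_j^p-y_j$ is a unit, $\ell'$ then has a unique generator $w$ with $w_i=0$ and $w_j=1$. Hence $W_{ij}$ is obtained from $U_{ij}$ by adjoining functions $w_k$ subject to
\begin{equation}\label{eq chart}
y_k^p-y_k=w_k^p\,(y_j^p-y_j),\qquad k\neq i,j.
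\end{equation}
In homogeneous terms, $w_k^p=q_{ik}/q_{ij}$.

It follows that $\pi$ is a finite flat universal homeomorphism, and that the $p$-th power of a local section of $\pi_*\Oo_W$ lies in $\Oo_U$. The Jacobian matrix of \eqref{eq chart} with respect to the variables $y_k$, for $k\neq i,j$, is minus the identity. Thus $y_j$ and the $w_k$ are \'etale coordinates on $W_{ij}$. In particular, $W$ is smooth and geometrically integral of dimension $N$.

\begin{lemma}\label{lemma canonical}
We have a linear equivalence $-pK_W\sim\bigl(N-p(p-2)\bigr)H$.
\end{lemma}
\begin{proof}
Let $\mathcal S$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on $\Gr$, and put $\sigma=c_1(\mathcal Q)$. The flag variety $\{y\in\ell\}$ has dimension $2N-1$ and anticanonical class
\[
(2H-\sigma)+(N+1)\sigma=2H+N\sigma.
\]
In its open subset lying over $U$, the variety $W$ is the zero scheme of a section of $F^*\mathcal Q\otimes\Oo(1)$. This bundle has rank $N-1$, which is the codimension of $W$, and first Chern class $p\sigma+(N-1)H$. By adjunction,
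\[
-K_W\sim(3-N)H+(N-p)\sigma.
\]
On $W$ the line $F(\ell)$ is spanned by the distinct points $y$ and $F(y)$. Hence $F^*\mathcal S|_W\cong\Oo_W(-1)\oplus\Oo_W(-p)$, and so $p\sigma\sim(p+1)H$. Substituting gives the result.
\end{proof}

\begin{lemma}\label{lemma sections}
The line bundle $\Oo_W(p+1)$ is very ample. For every $k$ there is an effective divisor $D_k$ on $W$ with $\divi(y_k)=pD_k$, and $\Oo_W(-D_k)(p+1)$ is globally generated.
\end{lemma}
\begin{proof}
For distinct $i,j,k$, let $w_k$ be the coordinate on $W_{ij}$, and consider the rational section $r_{ijk}=w_kq_{ij}$ of $\Oo_W(p+1)$. We have
\[
r_{ijk}^p=q_{ik}q_{ij}^{p-1},
\]
so $r_{ijk}$ is regular because $W$ is normal. Consider the span of the $r_{ijk}$ and of the forms of degree $p+1$ in $y$. It contains $q_{ij}$, and the quotients of its elements by $q_{ij}$ generate the coordinate ring of $W_{ij}$. It therefore defines an immersion of $W$.

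If $k\in\{i,j\}$, then $y_k$ has no zero on $W_{ij}$. Otherwise, \eqref{eq chart} shows that near its zero locus $y_k$ is a unit times $w_k^p$. This defines $D_k$, with local equation $w_k$ along $D_k\cap W_{ij}$. Since $y_k$ divides $q_{ik}$, we have $\divi(r_{ijk})\geq D_k$ on the whole of $W$. The sheaf $\Oo_W(-D_k)(p+1)$ is thus generated by the global section $r_{ijk}$ along $D_k\cap W_{ij}$, and by $y_k^{p+1}$ away from $D_k$.
\end{proof}

We put
\[
c\coloneqq p(p+1),\qquad L\coloneqq\Oo_W(D_1-D_0).
\]
Note that $c$ does not depend on $N$. Multiplication by $y_1/y_0$ gives an isomorphism $\phi\colon L^p\to\Oo_W$, and the pair $(L,\phi)$ defines a $\mu_p$-torsor over $W$.

\begin{cor}\label{cor gg}
The line bundle $\Oo_W(c)$ is very ample, and $L^j(c)$ is globally generated for every integer $j$.
\end{cor}
\begin{proof}
Since $pD_0\sim H$, for $0\leq j<p$ we have
\[
L^{-j}(c)\cong\Oo_W\bigl(-jD_1-(p-j)D_0\bigr)(c+1).
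\]
Both statements now follow from Lemma~\ref{lemma sections}.
\end{proof}

\subsection{Logarithmic forms}
By Lemma~\ref{lemma sections}, locally on $W$ we can write $y_k/y_0=u_kg_k^p$, where $u_k$ is a unit and $g_k$ is a local equation of $D_k-D_0$. Hence the forms
\[
\omega_k\coloneqq\dlog(y_k/y_0)=\dlog(u_k),\qquad 1\leq k\leq N,
\]
are regular on $W$. They all lie in one invertible subsheaf of $\Omega^1_W$. Indeed, on $W_{ij}$ normalise $y_i=1$ and put $\theta_{ij}=dy_j/(y_j^p-y_j)$. Differentiating \eqref{eq chart} gives
\[
dy_k=w_k^p\,dy_j=(y_k^p-y_k)\,\theta_{ij},
\]
and the outer equality also holds for $k=i,j$. Therefore
\begin{equation}\label{eq forms}
\omega_k=h_k\,\theta_{ij}\ \text{ on }W_{ij},\qquad\text{where }\ h_k\coloneqq y_k^{p-1}-y_0^{p-1}.
\end{equation}
Every common zero of $h_1,\ldots,h_N$ in $\Pp^N$ belongs to $\Pp^N(\Ff_p)$. We thus obtain a morphism
\[
\psi=(h_1:\cdots:h_N)\colon W\longrightarrow\Pp^{N-1},\qquad\psi^*\Oo(1)=\Oo_W(p-1).
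\]

\subsection{Evaluation at rational points}
The unit $u_k$ is well defined up to the $p$-th power of a unit. So a point $s\in W(K)$ determines classes $u_k(s)\in K^\times/K^{\times p}$, and
\[
s^*\omega_k=\dlog\bigl(u_k(s)\bigr)\in\Omega^1_K.
\]
The local generator $g_1^{-1}$ of $L$ satisfies $\phi(g_1^{-p})=u_1$. Thus $s\mapsto u_1(s)$ is the evaluation map of the torsor $(L,\phi)$.

\begin{prop}\label{prop finite}
Let $Y\subset W_K$ be a closed subscheme which is proper over $K$. There is a finite closed subscheme $\Phi\subset Y$ which contains every $s\in Y(K)$ with $u_1(s)\neq1$.
\end{prop}
\begin{proof}
The image $\pi(Y)$ is closed in $\Pp^N_K$ and does not meet $\Pp^N(\Ff_p)$. Hence its closure in $\Pp^N\times C$ meets $\Pp^N(\Ff_p)\times C$ only over a finite set $T$ of places.

Let $s\in Y(K)$ and $v\notin T$. Then $\pi(s)$ extends to an $\Oo_{C,v}$-point of $U$. As $\pi$ is finite, $s$ extends to an $\Oo_{C,v}$-point of $W$. So $s^*\omega_k$ is regular at $v$. At the places of $T$ it has at most simple poles, being logarithmic. Consequently
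\[
s^*\omega_k\in H^0\bigl(C,\Omega^1_C(T)\bigr)\qquad\text{for all }k,
\]
and this is a finite group.

Assume now that $u_1(s)\neq1$, that is, $s^*\omega_1\neq0$. Choose $i,j$ with $s\in W_{ij}(K)$. By \eqref{eq forms} we have $s^*\omega_k=h_k(s)\,s^*\theta_{ij}$, so $s^*\theta_{ij}\neq0$ and
\[
\psi(s)=(s^*\omega_1:\cdots:s^*\omega_N).
\]
This leaves finitely many possibilities for $\psi(s)$. Finally, $\psi|_Y$ is finite, because $Y$ is proper and $\Oo_Y(1)$ is ample. We take for $\Phi$ the union of the corresponding fibres.
\end{proof}

The next result is a precise version of Theorem~\ref{thm base}, which follows from it by taking $N$ large.

\begin{prop}\label{prop base}
Let $a\in K^\times\setminus K^{\times p}$. There are a smooth, projective, geometrically integral subvariety $S\subset W_K$ of dimension $N-2$ and a point $s_0\in S(K)$ such that:
\begin{enumerate}
\item $u_1(s_0)$ is the class of $a$, and $u_1(s)=1$ for every other $s\in S(K)$;
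\item $-K_S\equiv\bigl(N/p-(p-2)-4c\bigr)H$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $a\notin\Ff_p$, the values $y=(1:a:0:\cdots:0)$ and $w_2=\cdots=w_N=0$ define a point $s_0\in W_{01}(K)$. It satisfies $u_1(s_0)=a$.

Let $\Lambda_0\subset H^0(W_K,\Oo(c))$ be spanned by the $p$-fold products of the sections used in Lemma~\ref{lemma sections}. It defines an immersion of $W_K$ and contains all forms of degree $c$ in $y$. Let $\Lambda$ consist of the elements of the span of $\Lambda_0\cdot\Lambda_0$ which vanish at $s_0$. It contains the products $ff'$ with $f,f'\in\Lambda_0$ and $f(s_0)=0$. At a geometric point other than $s_0$ these products span all $1$-jets, and at $s_0$ they span the cotangent space. So Lemma~\ref{lemma Bertini} applies, with $Z=\{s_0\}$, on $W_K$ and on every smooth divisor of $W_K$ through $s_0$.

For $f\in\Lambda$, the section $f^p$ comes from $U_K$. It is therefore a form $G_f(y)$ of degree $2cp$, whose coefficients depend polynomially on $f$. Let $e\in\Pp^N(\Ff_p)$. The condition $G_f(e)\neq0$ is open. It is also nonempty, since we can take for $f$ the $2c$-th power of a linear form which vanishes at $\pi(s_0)$ but not at $e$.

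Hence, for general $f_1\in\Lambda$, the divisor $Y=\{f_1=0\}$ is smooth and the projective hypersurface $\{G_{f_1}=0\}$ is contained in $U_K$. As $Y$ is finite over this hypersurface, it is projective. Let $\Phi\subset Y$ be given by Proposition~\ref{prop finite}. For general $f_2\in\Lambda$, the divisor $S=\{f_2=0\}\subset Y$ is smooth and does not meet $\Phi\setminus\{s_0\}$. This proves (1).

The scheme $S$ is universally homeomorphic to $\{G_{f_1}=G_{f_2}=0\}\subset\Pp^N_K$. So it is geometrically connected, and hence geometrically integral. Assertion (2) follows from Lemma~\ref{lemma canonical} by adjunction.
\end{proof}

\section{Prescribing the rational points}\label{sec points}
We now prove Theorem~\ref{thm main} and its consequences. Fix a cyclic extension $K'/K$ of degree $p$, for instance the constant one, and a generator $\gamma$ of its Galois group. Let $a\in K^\times$ be a uniformiser at a place which is inert in $K'$. Then $a$ is not a norm from $K'$. In particular it is not a $p$-th power. Let $S$ and $s_0$ be given by Proposition~\ref{prop base}; the integer $N$ will be chosen later. We keep the notation $L$ for the restriction of $L$ to $S$.

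\subsection{A Severi--Brauer scheme}
Let $n\geq1$ be such that $p$ divides $n+1$, and consider the vector bundle
\[
\mathcal E\coloneqq(\Oo_S\oplus L\oplus\cdots\oplus L^{p-1})^{\oplus(n+1)/p}.
\]
The identity maps $L^j\otimes L\to L^{j+1}$ for $j<p-1$, together with $a^{-1}\phi\colon L^p\to\Oo_S$, define an isomorphism $\mathcal E\otimes L\to\mathcal E$. It induces an $S$-automorphism $\tau$ of the bundle $\Pp(\mathcal E)$ of lines in $\mathcal E$. In terms of a local generator of $L$, the automorphism $\tau$ is given by a block diagonal matrix $M$, each block being the companion matrix of $z^p-u_1/a$. Thus
\begin{equation}\label{eq M}
M^p=(u_1/a)\cdot\mathrm{Id},
\end{equation}
and $\tau^p$ is the identity. By Galois descent, the quotient
\[
P\coloneqq\bigl(\Pp(\mathcal E)\times_K\Spec K'\bigr)/\langle\tau\times\gamma\rangle
\]
is a smooth projective $K$-variety with a smooth morphism $\rho\colon P\to S$, and $P_{K'}\cong\Pp(\mathcal E)_{K'}$ over $S_{K'}$. Put $P_0=\rho^{-1}(s_0)$.

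\begin{prop}\label{prop SB}
We have $P_0\cong\Pp^n_K$ and $P(K)=P_0(K)$.
\end{prop}
\begin{proof}
A rational point of $P$ over $s\in S(K)$ is represented by a nonzero vector $x\in (K')^{n+1}$ such that $M(s)\gamma(x)=\mu x$ for some $\mu\in (K')^\times$. Applying the semilinear map $M(s)\gamma$ to $x$ a total of $p$ times and using \eqref{eq M}, we find
\[
u_1(s)/a=\mathrm N_{K'/K}(\mu).
\]
If $s\neq s_0$, then $u_1(s)$ is a $p$-th power, hence a norm. This would make $a$ a norm, a contradiction.

Near $s_0$ we may take $u_1=y_1/y_0$. Then $M(s_0)$ is a permutation matrix, and $x=(1,\ldots,1)$ gives a rational point of $P_0$. A form of $\Pp^n$ with a rational point is isomorphic to $\Pp^n_K$.
\end{proof}

Let $\xi=\Oo_{\Pp(\mathcal E)}(1)$. Since $\tau^*\xi$ differs from $\xi$ by a power of $L$, the class of $\xi^p$ on $P_{K'}$ is Galois invariant. As $P$ has a rational point, it comes from a line bundle $\mathcal M$ on $P$. In numerical formulas we write $\xi$ additively, and regard it as the class $\mathcal M/p$.

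\begin{lemma}\label{lemma P}
Let $d$ be a positive multiple of $p$.
\begin{enumerate}
\item We have $-K_P\equiv(n+1)\xi-\rho^*K_S$, and $\alpha\xi+\beta H$ is ample for all rational numbers $\alpha,\beta>0$.
\item The line bundle $\mathcal M^{d/p}(2c)$ is very ample.
\item The restriction map $H^0\bigl(P,\mathcal M^{d/p}(3c)\bigr)\to H^0\bigl(P_0,\Oo_{\Pp^n}(d)\bigr)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
All assertions can be checked over $K'$. The formula for $K_P$ holds because $\det\mathcal E$ is torsion. Each of the $n+1$ fibre coordinates on $\Pp(\mathcal E)$ is a section of $\xi\otimes L^j$ for some $j$. Their $p$-th powers are therefore sections of $\xi^p$ without common zeros. Together with $\pi\circ\rho$, they define a finite morphism to $\Pp^n\times\Pp^N$. This proves (1).

The sheaf $\rho_*\xi^d=\Sym^d\mathcal E^\vee$ is a direct sum of powers of $L$. So $(\rho_*\xi^d)(c)$ is globally generated, by Corollary~\ref{cor gg}. Hence $\xi^d(c)$ defines a closed immersion of $P_{K'}$ into the product of $S_{K'}$ with a projective space. Since $\Oo_S(c)$ is very ample, (2) follows by the Segre embedding. Finally, (3) holds because $(\rho_*\xi^d)(3c)$ is globally generated at $s_0$.
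\end{proof}

\subsection{Norm hypersurfaces}
We next replace $V$ with a singular hypersurface of small degree.

\begin{lemma}\label{lemma norm}
Let $V$ be a projective $K$-scheme. There are integers $1\leq d\leq n$, with $d$ and $n+1$ divisible by $p$, and a hypersurface $Z\subset\Pp^n_K$ of degree $d$ which contains $V$ as a closed subscheme and satisfies $Z(K)=V(K)$.
\end{lemma}
\begin{proof}
Write $V\subset\Pp^r_K$ as the zero scheme of forms $f_1,\ldots,f_b$ of the same degree $e\geq1$ in $x_0,\ldots,x_r$. Let $\nu$ be a multiple of $p$, and put
\[
d=e\nu,\qquad n=(e+1)\nu-1.
\]
We take $\nu$ so large that $n>r$ and $b+n-r\leq\nu^2$.

Let $D$ be a central division algebra of degree $\nu$ over $K$. For example, take the cyclic algebra formed from the constant extension of degree $\nu$ and a uniformiser at a place which is inert in it. Choose $K$-linearly independent elements $\epsilon_1,\ldots,\epsilon_{b+n-r}$ of $D$, and let $Z$ be defined by
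\[
G\coloneqq\Nrd\Bigl(\sum_{i=1}^{b}f_i\,\epsilon_i+\sum_{i=1}^{n-r}x_{r+i}^e\,\epsilon_{b+i}\Bigr).
\]
This is a form of degree $d$ in the ideal of $V\subset\Pp^r\subset\Pp^n$. The reduced norm of $D$ has no nontrivial zero over $K$. So $G$ vanishes at a rational point only if all the $f_i$ and all the $x_{r+i}$ vanish there. Hence $G\neq0$ and $Z(K)=V(K)$.
\end{proof}

\subsection{The Fano variety}
\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $Z=\{G=0\}\subset\Pp^n_K$ and $d$ be given by Lemma~\ref{lemma norm}. Choose
\[
N\geq\max(11p^3,\;n+3),
\]
construct $S$ and $P$ as above, and identify $P_0$ with $\Pp^n_K$. Let
\[
\Lambda\subset H^0\bigl(P,\mathcal M^{d/p}(3c)\bigr)
\]
be the space of sections whose restriction to $P_0$ is a scalar multiple of $G$. By Lemma~\ref{lemma P}(3), the scalar is nonzero for a general element of $\Lambda$.

The space $\Lambda$ contains all products $(\rho^*f)\,f'$, where $f\in H^0(S,\Oo_S(c))$ vanishes at $s_0$ and $f'\in H^0(P,\mathcal M^{d/p}(2c))$. Both of these line bundles are very ample. At a geometric point outside $P_0$ we can choose $f$ nonvanishing, so the products span all $1$-jets. At a geometric point of $P_0$ we can choose $f'$ nonvanishing, so the products span the conormal space of $P_0$. This space has dimension $N-2>n=\dim P_0$. By Lemma~\ref{lemma Bertini}, a general element of $\Lambda$ defines a smooth divisor $X\subset P$ with $X\cap P_0=Z$.

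The divisor $X$ is ample, so it is geometrically connected, and hence geometrically integral. Adjunction gives
\[
-K_X\equiv(n+1-d)\,\xi+\bigl(N/p-(p-2)-7c\bigr)H.
\]
The first coefficient is positive. The second is at least
\[
11p^2-(p-2)-7p(p+1)=4p(p-2)+2>0.
\]
So $X$ is Fano, by Lemma~\ref{lemma P}(1). It contains $V$, and Proposition~\ref{prop SB} gives
\[
X(K)=(X\cap P_0)(K)=Z(K)=V(K).
\]

It remains to check that the construction is effective. The variety $W$, the sections of Lemma~\ref{lemma sections} and the form $G$ are explicit. In Proposition~\ref{prop finite}, the set $T$ is found by elimination, and the finite group $H^0(C,\Omega^1_C(T))$ is a Riemann--Roch space. So $\Phi$ is computable. The Galois descent defining $P$ and $\mathcal M$, and the spaces of sections on the projective varieties $S$ and $P$, are computed by Gr\"obner bases and linear algebra. Finally, we made three general choices. Each time, the conditions imposed were the smoothness of a divisor and the nonvanishing of a form or section at finitely many points or on $P_0$. These conditions can be tested, so a suitable element is found by enumerating the relevant $K$-vector space.
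\end{proof}

\begin{rmk}\label{rmk SRC}
The variety $X$ is not separably rationally connected. Indeed, by \eqref{eq forms} the quotients $\omega_k/h_k$ glue to a nowhere vanishing section $\Theta$ of $\Omega^1_W(1-p)$. The conormal bundle of $S$ in $W_K$, twisted by $\Oo(1-p)$, has no nonzero sections. So $\Theta$ has nonzero image in $\Omega^1_{S/K}(1-p)$. As $\rho$ is smooth and $X\to S$ is surjective, its pullback to $P$ does not vanish identically along $X$. The conormal bundle of $X$ is anti-ample, so by the same argument $\Theta$ has nonzero image in $\Omega^1_{X/K}(1-p)$. Thus some $\omega_k$ gives a nonzero global $1$-form on $X$. Separably rationally connected varieties have no such forms \cite[Corollary~IV.3.8]{Kol96}.
\end{rmk}

\begin{rmk}
Proposition~\ref{prop SB} and Lemma~\ref{lemma norm} both use nontrivial classes in $\Br(K)$. The method therefore does not apply to $C_1$ fields such as $\overline{\Ff}_p(t)$.
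\end{rmk}

\subsection{Consequences for the Hasse principle and decidability}
Corollary~\ref{cor finite} is immediate from Theorem~\ref{thm main}. When $V$ is one rational point we can take $e=1$ and $\nu=p$ in Lemma~\ref{lemma norm}, so that $X$ has dimension $11p^3+2p-4$.

\begin{proof}[Proof of Corollary~\ref{cor BM}]
By \cite{Poo10} for $p\neq2$ and \cite{Viray} for $p=2$, there is a smooth projective variety $V/K$ which has no rational points and whose \'etale Brauer--Manin set is nonempty. Let $V\subset X$ be given by Theorem~\ref{thm main}. Then $X(K)=\emptyset$. By functoriality, the \'etale Brauer--Manin set of $V$ maps to that of $X$, which is contained in $X(\A_K)^{\Br(X)}$.
\end{proof}

For Corollary~\ref{cor H10} we must pass from affine to projective schemes. Over number fields such a reduction is given in \cite{Poo09}. We include a short argument valid for all $p$, which uses quaternion algebras as in \cite{Poo09b}.

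\begin{lemma}\label{lemma affine}
There are an open subset $B^\circ$ of $B=\Pp^3_K\times\Pp^1_K$ with $B^\circ(K)=B(K)$ and a morphism $t\colon B^\circ\to\A^1_K$ which is surjective on rational points.
\end{lemma}
\begin{proof}
Fix distinct places $v_1,v_2,v_3$, and give $K$ the topology induced from $K_{v_1}\times K_{v_2}$. On a finite field the map $z\mapsto z-z^2$ is not injective, hence not surjective. So over every finite field some polynomial $z^2-z+b$ is irreducible. By weak approximation there is a nonempty open set $O\subset K^\times$ such that $z^2-z+b^{-1}$ is irreducible over both $K_{v_1}$ and $K_{v_2}$ for all $b\in O$.

Let $Q$ be the quaternion algebra over $K$ ramified exactly at $v_1$ and $v_2$. The rational function $\beta=\Trd^2/\Nrd$ on $\Pp(Q)=\Pp^3_K$ is regular at every rational point. For $b\in O$, the quadratic field defined by $z^2-z+b^{-1}$ splits $Q$ locally everywhere. It therefore splits $Q$, and so embeds in $Q$. Thus $\beta$ takes every value in $O$ at some rational point.

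Next, choose $b'\in K$ which vanishes at $v_1$ and $v_2$ and is such that $f(z)=z^2-z+b'$ is irreducible over $K_{v_3}$. The function $1/f$ on $\Pp^1_K$ is regular at every rational point. By Hensel's lemma, $f$ has roots in $K_{v_1}$ and in $K_{v_2}$.

Fix $b_0\in O$, put $t=(\beta-b_0)/f$, and let $B^\circ$ be the domain of definition of $t$. Given $x\in K$, weak approximation provides $z\in K$ with $f(z)$ so close to $0$ that $b_0+xf(z)\in O$. This element is a value of $\beta$, so $x$ is a value of $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor H10}]
Hilbert's tenth problem is undecidable over every global function field \cite{Pheidas,Videla,Shl,Eis}. That is, no algorithm decides whether a closed subscheme $A\subset\A^r_K$ has a rational point.

Given $A$, let $V$ be the closure in $B^r$ of the preimage of $A$ under $t^r\colon(B^\circ)^r\to\A^r_K$. It is computable from $A$. Every rational point of $V$ lies in $(B^\circ)^r$. So by Lemma~\ref{lemma affine}, $V(K)$ is empty if and only if $A(K)$ is. By Theorem~\ref{thm main} we can compute a Fano variety $X$ with $X(K)=V(K)$. An algorithm for Fano varieties would therefore decide whether $A(K)$ is empty.
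\end{proof}

\end{document}
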